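\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbk}{{\Bbbk}}
\newcommand{\kbar}{{\overline{\Bbbk}}}
\newcommand{\Lbar}{{\overline{L}}}
\newcommand{\bbP}{{\mathbb{P}}}
\newcommand{\bbA}{{\mathbb{A}}}
\newcommand{\bbF}{{\mathbb{F}}}
\newcommand{\bbG}{{\mathbb{G}}}
\newcommand{\frakS}{\mathfrak{S}}
\newcommand{\frakA}{\mathfrak{A}}
\newcommand{\perf}{{\mathrm{perf}}}
\newcommand{\Gal}{\operatorname{Gal}}

\begin{document}

\title[Unirationality of rational surfaces]{Unirationality of geometrically
rational surfaces over perfect fields of characteristic 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every del Pezzo surface of degree 1 or 2 over a perfect
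field of characteristic 2 is unirational. Consequently, a geometrically
rational surface over such a field is unirational if and only if it has a
rational point. As an application, we show that every threefold fibered in
rational surfaces over $\bbP^1$, over an algebraically closed field of
characteristic 2, is unirational.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective surface over a field $\bbk$ which becomes
rational over the algebraic closure. We say that $X$ is \emph{unirational}
if there is a dominant rational map $\bbP^N \dashrightarrow X$ over
$\bbk$; one may then take $N=2$ (see \cite{Ohm}). A unirational surface
has a $\bbk$-point, and it is a long-standing question whether the
converse holds.

By a theorem of V.~Iskovskikh \cite{Isk}, it suffices to consider conic
bundles and del Pezzo surfaces. For del Pezzo surfaces of degree
$d \ge 3$ the answer is positive, by work of B.~Segre, Yu.~Manin and
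J.~Koll\'ar (see \cite{Manin}, \cite{Kol02}). For $d=2$ it is known over
finite fields \cite{STV}, \cite{FL}, and over other fields under
assumptions on the point or on the characteristic (see \cite{STV},
\cite{Gao}).

The case $d=1$ is the least understood. Here $X$ always has a rational
point, but even the Zariski density of $X(\bbk)$ is open in general (see
\cite{SL}). In characteristic $\ne 2$, Koll\'ar and M.~Mella \cite{KM}
proved unirationality when $X$ has a conic bundle. The first unirational
examples of Picard rank one were found only recently, by I.~Cheltsov,
K.~Loginov, D.~Orlov and Yu.~Prokhorov \cite{CLOP}, who also answered the
question for all real surfaces. Their surfaces are Jacobians of
anticanonical pencils on surfaces of higher degree. As they show, this
restricts the Galois action on the Picard lattice.

In characteristic $2$, I.~Dolgachev and A.~Duncan \cite{DD} found that a
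quartic del Pezzo surface over a perfect field always has a canonical
point, and is therefore unirational. We show that the same conclusion
holds in the two hardest degrees.

\begin{thm}\label{thm:dP}
Every del Pezzo surface of degree $1$ or $2$ over a perfect field of
characteristic $2$ is unirational.
\end{thm}

No assumption is made on the Galois action, on the generality of the
surface, or on the size of the field. This answers the question above for
all such fields.

\begin{thm}\label{thm:main}
A smooth projective geometrically rational surface over a perfect field
$\bbk$ of characteristic $2$ is unirational if and only if it has a
$\bbk$-point. In particular, every such surface over $\bbF_{2^n}$ is
unirational.
\end{thm}

Thus, when $\bbk$ is infinite, the rational points are Zariski dense as
soon as there is one. Since the theorems apply to perfect closures of
function fields, they also have consequences in higher dimension.

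\begin{corollary}\label{cor:fibrations}
Let $Y \to B$ be a dominant morphism of varieties over a perfect field
$\bbk$ of characteristic $2$. Then $Y$ is unirational in each of the
following cases:
\begin{enumerate}
\item $B$ is unirational and the generic fiber is a smooth del Pezzo
surface of degree $1$, $2$ or $4$;
\item $\bbk$ is algebraically closed, $B=\bbP^1$, and the geometric
generic fiber is an integral rational surface.
\end{enumerate}
\end{corollary}

Our parametrizations are in general inseparable, and we make no claim
about separable unirationality. Over an imperfect field of characteristic
$2$, the theorems give unirationality only after a finite purely
inseparable extension.

The proof in degree $1$ uses two constructions. If the anticanonical
pencil is generically ordinary, its points of order $2$ sweep out a
rational curve. Through the generic point of this curve we draw a second
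rational curve, by the osculation method of C.~Salgado and R.~van
Luijk~\cite{SL}. They exclude both characteristic $2$ and points of order
$2$, which is exactly the case we need.

If the pencil is supersingular, there is usually no such curve. We then
take a Galois orbit of rational bisections, all branched over a single
point of $\bbP^1$, and add them in the group law. In characteristic $2$
the compositum of any number of such double covers still has genus $0$.
The difficulty is to show that it does not extend the field of constants.
This comes from a monodromy computation and the vanishing of two traces.

The paper is organized as follows. Section~\ref{sec:prelims} fixes
notation. Sections~\ref{sec:torsion} and~\ref{sec:sums} contain the two
constructions. In Section~\ref{sec:ss} we treat the remaining
supersingular pencils, and in Section~\ref{sec:proofs} we deduce the
results stated above.

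\section{Preliminaries on del Pezzo surfaces}
\label{sec:prelims}

Throughout, $\bbk$ is a perfect field of characteristic $2$. A prime
denotes the derivative of a function of one variable.

\subsection{Parameter fields}

A \emph{parameter field} is the perfect closure
$L=\bbk(b_1,\ldots,b_n)^\perf$ of a purely transcendental extension of
$\bbk$. A parameter field over $L$ is again a parameter field over $\bbk$.

\begin{lem}\label{lem:param}
Let $X$ be a geometrically integral variety over $\bbk$ and let $L$ be a
parameter field. Then $X$ is unirational in each of the following cases:
\begin{enumerate}
\item $\bbk(X)$ embeds in $L$ over $\bbk$;
\item $L(X)^\perf \cong L(X^\flat)^\perf$ over $L$ for a unirational
$L$-variety $X^\flat$;
\item $X$ is a surface and there is a non-constant map
$\bbP^1_L \dashrightarrow X_L$ whose image has a closure in $X_\Lbar$
that is not defined over $\kbar$.
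\end{enumerate}
\end{lem}

\begin{proof}
In case (1), the finitely generated field $\bbk(X)$ lies in
$\bbk(b_1^{1/2^N},\ldots,b_n^{1/2^N})$ for some $N$. Case (2) follows from
(1). In case (3), the morphism $\operatorname{Spec} L(s) \to X$ is
dominant, since otherwise the curve would be a component of $Z_\Lbar$ for
a curve $Z \subset X$. So (1) applies again.
\end{proof}

We will also use that every smooth conic over a perfect field of
characteristic $2$ has a rational point. Indeed, on a line through the
radical of the polar form, the quadratic form is a square.

\subsection{Artin-Schreier classes}

Let $L$ be a perfect field containing $\bbk$ and let $\wp(g)=g^2+g$. For
$F_1,F_2 \in L(t)$ we write $F_1 \equiv F_2$ if $F_1+F_2 \in \wp(L(t))$.
Given a point $r \in \bbP^1(\Lbar)$, put $\theta=1/(t-r)$, or $\theta=t$
if $r=\infty$. Since $g^2 \equiv g$, the polar part of a function at $r$
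is equivalent to a unique linear combination of odd powers of $\theta$.
This \emph{reduced polar part} depends only on the class of the function.
The pole is \emph{removable} if its reduced polar part is zero. The
reduction is achieved by adding $\wp(g)$ for a unique polar part $g$, so
it is compatible with the Galois action. For example,
\begin{equation}\label{eq:reduce}
c_4\theta^4+c_2\theta^2+c_1\theta \equiv \beta\theta, \qquad
\beta^4=c_4+c_2^2+c_1^4 .
\end{equation}
If $N$ and $a$ are polynomials and $r$ is a simple root of $a$, it follows
that
\begin{equation}\label{eq:removable}
N/a^2 \text{ has a removable pole at } r
\iff N'(r)=a'(r)\sqrt{N(r)} .
\end{equation}

\subsection{Weierstrass equations}

A del Pezzo surface $X$ of degree $1$ is a smooth sextic in
$\bbP(1,1,2,3)$, with affine equation
\begin{equation}\label{eq:W}
y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6, \qquad
a_i=\sum_{j=0}^i a_{ij}t^j .
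\end{equation}
We count $t=\infty$ as a root of $a_i$ when $\deg a_i<i$. The following
facts are standard (see \cite{DM} and \cite[\S 10]{Shioda}). Equation
\eqref{eq:W} defines an elliptic curve $E$ over $\bbk(t)$, so $a_1$ and
$a_3$ are not both zero. The group $E(\kbar(t))$ is the lattice $E_8$; in
particular, it is torsion-free. Over any algebraically closed extension of
$\bbk$, the points of $E$ with $x,y$ polynomials of degrees at most $2,3$
are the $240$ exceptional curves of $X$. These are all defined over
$\kbar$.

Suppose that $a_1=0$. We then write $a=a_3$ and $A=a^2$. The inverse of
$(x,y)$ is $(x,y+a)$, so $E$ has no point of order $2$ over any field.
Replacing $x$ by $x+a_2$, we may assume that $a_2=0$. With $w=y/a$, the
equation becomes
\begin{equation}\label{eq:AS}
w^2+w=F(x), \qquad F(x)=\frac{x^3+a_4x+a_6}{A}.
\end{equation}
A polynomial $q \in \kbar[t]$ of degree at most $2$ is a \emph{tritangent}
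if $F(q) \in \wp(\kbar(t))$. The tritangents are the $x$-coordinates of
the exceptional curves, so there are $120$ of them.

When $a_1=0$, the polynomial $J=a_4+a_2^2$ is unchanged if we add a
polynomial in $t$ to $x$ or to $y$. It changes by $s^4+as$ under
$y \mapsto y+s(t)x$. We call $X$ \emph{special} if $J=s^4+as$ for some
$s \in \kbar[t]$. If $X$ is special and $a$ is an irreducible cubic, then
$s$ is unique and of degree at most $1$. Hence $s$ is defined over $\bbk$,
and $X$ has an equation $y^2+ay=x^3+a_6$.

\begin{lem}\label{lem:smooth}
Consider a surface $y^2+ay=\gamma x^3+b_2x^2+b_4x+b_6$, where $\gamma$ is
a non-zero constant and $a,b_i$ are polynomials in $t$. Let $r$ be a root
of $a$ with $b_6(r)=b_6'(r)=0$. The surface is smooth along $t=r$ if and
only if neither of
\[
b_4, \qquad a'\sqrt{b_2}+b_4'+b_2'\sqrt{b_4/\gamma}
\]
vanishes at $r$.
\end{lem}

\begin{proof}
The fiber is singular only at the point with $\gamma x^2=b_4$ and
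$y=\sqrt{b_2}\,x$. The derivative of the equation with respect to $t$ at
this point is $x(a'\sqrt{b_2}+b_4'+b_2'x)$.
\end{proof}

\section{Curves of points of order 2}
\label{sec:torsion}

\begin{prop}\label{prop:torsion}
A surface $X$ over $\bbk$ with equation \eqref{eq:W} is unirational in
each of the following cases:
\begin{enumerate}
\item $X$ is a del Pezzo surface and $a_1 \ne 0$;
\item $a_1=0$ and $a_3$ has a simple root in $\bbP^1(\bbk)$.
\end{enumerate}
In the second case, $X$ need not be smooth.
\end{prop}

\begin{proof}
In each case we choose an irreducible curve $\Gamma \subset X$ on which
$a_1x+a_3=0$, a parameter field $L$, and a point $P \in X(L)$ lying over
the generic point of $\Gamma$. We then change coordinates over $L$ so that
$P$ is the origin and
\begin{equation}\label{eq:normal}
a_{30}=a_{60}=a_{61}=0, \qquad a_{31}a_{40} \ne 0 .
\end{equation}

Assume this has been done. We substitute
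\[
x=x_2t^2, \qquad y=st+y_2t^2+y_3t^3
\]
in \eqref{eq:W}. Then $a_1x+a_3=h_1t+h_2t^2+h_3t^3$, where $h_1=a_{31}$,
$h_2=a_{32}+a_{10}x_2$ and $h_3=a_{33}+a_{11}x_2$. The coefficients of
$t^2,t^3,t^4$ in the equation vanish when
\begin{align*}
a_{40}x_2&=s^2+h_1s+a_{62},\\
h_1y_2&=h_2s+a_{41}x_2+a_{63},\\
h_1y_3&=y_2^2+h_2y_2+h_3s+a_{20}x_2^2+a_{42}x_2+a_{64}.
\end{align*}
These formulas define $x_2,y_2,y_3 \in L[s]$, of degrees at most $2,3,6$.
What remains of \eqref{eq:W} is $t^5(U+Vt)=0$, where
\begin{align*}
U&=h_2y_3+h_3y_2+a_{21}x_2^2+a_{43}x_2+a_{65},\\
V&=y_3^2+h_3y_3+x_2^3+a_{22}x_2^2+a_{44}x_2+a_{66}.
\end{align*}
We will check that $U$ and $V$ are non-zero and that
\begin{equation}\label{eq:degrees}
\deg V-\deg U=4 .
\end{equation}
Setting $t=U/V$ then gives a non-constant map
$\varphi:\bbP^1_L \dashrightarrow X_L$. The functions $t,x,y$ vanish at
$s=\infty$, so $\varphi(\infty)=P$. The function $a_1x+a_3$ vanishes there
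to order exactly $4$, so the image of $\varphi$ is not contained in
$\Gamma$. An irreducible curve defined over $\kbar$ and containing $P$ is
a component of $\Gamma_\kbar$. Hence Lemma~\ref{lem:param}(3) applies.

In case (1), let $\Gamma$ be the curve $x=a_3/a_1$, $y^2=D(t)$, where $D$
is the right side of \eqref{eq:W} evaluated at $x=a_3/a_1$. Since
$E(\kbar(t))$ has no point of order $2$, the function $D$ is not a square,
so $D' \ne 0$. Let $L=\bbk(b)^\perf$ and let $P$ be the point of $\Gamma$
with $t=b$. After translating $P$ to the origin, we have
$a_{30}=a_{60}=0$ and $a_{10} \ne 0$. Also $a_{40} \ne 0$, since the fiber
is smooth. Replacing $x$ by $x+(a_{61}/a_{40})t$ gives $a_{61}=0$.
Differentiating the equation of $\Gamma$ at the origin now gives
$D'(b)=a_{40}a_{31}/a_{10}$, which proves \eqref{eq:normal}. As
$a_{10} \ne 0$, the degrees of $h_2,y_2,y_3,U,V$ are exactly $2,3,6,8,12$.
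This proves \eqref{eq:degrees}.

In case (2), put the root at $t=0$ and let $\Gamma$ be the fiber over it.
Since $\bbk$ is perfect, we may assume that $\Gamma$ is $y^2=x^3$. Denote
the coefficients of this equation of $X$ by $\alpha_{ij} \in \bbk$, so
that $\alpha_{31} \ne 0$. Let $L=\bbk(\eta)^\perf$ and
$P=(0,\eta^2,\eta^3)$. Replace $y$ by $y+\eta^3$ and $x$ by
$x+\eta^2+x_1t$, where
\[
x_1=\alpha_{21}+\alpha_{31}\eta^{-1}+\alpha_{41}\eta^{-2}
+\alpha_{61}\eta^{-4}.
\]
Then \eqref{eq:normal} holds, $a_3$ is unchanged, and
\[
a_{40}=\eta^4,\quad a_{41}=\alpha_{41},\quad a_{20}=\eta^2,\quad
a_{21}=\alpha_{21}+x_1 .
\]
Put $e=(\alpha_{41}^2+\alpha_{31}^2\eta^2)/\alpha_{31}^3 \ne 0$. Up to
terms of lower degree in $s$, we find
\[
y_3=ex_2^2, \qquad U=(\alpha_{32}e+a_{21})x_2^2, \qquad V=e^2x_2^4 .
\]
The coefficient $\alpha_{32}e+a_{21}$ is non-zero, because $e$ is a
polynomial in $\eta$ while $a_{21}$ has a pole at $\eta=0$. This proves
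\eqref{eq:degrees}.
\end{proof}

Since $\bbk$ is perfect, a non-zero binary cubic without a simple rational
root is irreducible or has a triple root. In degree $1$ we are left with
these two possibilities for $a_3$, with $a_1=0$.

\section{Sums of bisections}
\label{sec:sums}

Let $X$ be a del Pezzo surface of degree $1$ with equation \eqref{eq:AS},
and let $L$ be a parameter field. Fix $t_0 \in \bbP^1(L)$ and put
$\theta=1/(t-t_0)$, or $\theta=t$ if $t_0=\infty$.

Let $\Omega$ be a non-empty finite set with a continuous action of
$\Gal(\Lbar/L)$. Suppose we are given Galois-equivariant families
$x_\omega,g_\omega \in \Lbar(t)$ and
$\beta_\omega,\varepsilon_\omega \in \Lbar$, indexed by $\Omega$, such
that
\begin{equation}\label{eq:bisection}
F(x_\omega)=\wp(g_\omega)+\beta_\omega\theta+\varepsilon_\omega .
\end{equation}
If $\beta_\omega \ne 0$, the curve $x=x_\omega(t)$ is a rational bisection
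whose normalization is branched only over $t_0$.

We identify subsets of $\Omega$ with vectors in $\bbF_2^\Omega$, and write
$\beta_S$ and $\varepsilon_S$ for the sums over a subset $S$. A
\emph{relation} is a subset $S$ with $\beta_S=0$.

\begin{prop}\label{prop:sum}
Assume the following.
\begin{enumerate}
\item The space of relations is spanned by a Galois-stable family
$\{S_j\}$ of pairwise disjoint subsets, each with at least three elements.
The family may be empty.
\item For each $j$ we have $\varepsilon_{S_j} \in \wp(L_j)$, where $L_j$
is the fixed field of the stabilizer of $S_j$.
\item Either $t_0 \notin \bbP^1(\kbar)$, or $t_0=\infty$ and some
$\beta_\omega$ is not in $\kbar$.
\end{enumerate}
Then $X$ is unirational.
\end{prop}

\begin{proof}
By (2), we may choose a Galois-equivariant family $c_j \in \Lbar$ with
$\wp(c_j)=\varepsilon_{S_j}$. Let $C \subset \bbA^1 \times \bbA^\Omega$ be
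the curve with equations
\[
w_\omega^2+w_\omega=\beta_\omega\theta+\varepsilon_\omega, \qquad
\sum_{\omega \in S_j}w_\omega=c_j .
\]
Letting the Galois group permute the coordinates $w_\omega$, we obtain a
model of $C$ over $L$.

Over $\Lbar$, the curve $C$ is a torsor over the $\theta$-line under the
subgroup $G \subset \bbF_2^\Omega$ orthogonal to all the $S_j$. By (1), a
non-trivial character of $G$ is given by a subset $S$ with
$\beta_S \ne 0$. The associated double cover
$w^2+w=\beta_S\theta+\varepsilon_S$ is irreducible. Therefore $C_\Lbar$ is
connected. Its equations are additive up to constants, so it is a
translate of a smooth connected one-dimensional subgroup of a vector
group. Thus $C_\Lbar \cong \bbA^1$. Since $L$ is perfect, the point at
infinity is rational, and $C \cong \bbA^1_L$.

By \eqref{eq:bisection}, we have points
$P_\omega=(x_\omega,\,a(g_\omega+w_\omega))$ in $E(\Lbar(C))$. They are
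permuted by the Galois group, so
\[
P=\sum_{\omega \in \Omega}P_\omega \in E(L(C)).
\]
The group $G$ acts on $P_\omega$ through a character
$\chi_\omega:G \to \{\pm1\}$. By (1), the $\beta_\omega$ are non-zero and
distinct, so the $\chi_\omega$ are non-trivial and distinct. Hence
\[
\sum_{g \in G}\chi_\omega(g)\,gP=|G|\,P_\omega .
\]
The right side is non-zero, because $E$ has no $2$-torsion. For the same
reason, an element of $G$ which fixes $P$ lies in the kernel of every
$\chi_\omega$, and so is trivial. It follows that the coordinates of $P$
generate $\Lbar(C)$ over $\Lbar(t)$. In other words, $P$ maps $C$
birationally onto a curve in $X_L$.

If this curve were defined over $\kbar$, then so would be the Galois cover
$C \to \bbP^1$, together with its quadratic subcovers. Each
$\beta_\omega\theta$ would then be equivalent over $\Lbar$ to an element
of $\kbar(t)$. Comparing reduced polar parts, we contradict (3). We
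conclude by Lemma~\ref{lem:param}(3).
\end{proof}

\begin{remark}
H.~Zou \cite{Zou} also shows that a rational multisection moves by
studying the cover of the base that it defines. He does this for
supersingular K3 surfaces over algebraically closed fields, where his
multisections come from torsors under the elliptic fibration.
\end{remark}

\section{Supersingular pencils}
\label{sec:ss}

In this section $X$ is a del Pezzo surface of degree $1$ with equation
\eqref{eq:AS}.

\subsection{The case of a triple root}

\begin{prop}\label{prop:triple}
If $a$ has a triple root, then $X$ is unirational.
\end{prop}

\begin{proof}
Put the root at infinity, so that $a$ is a non-zero constant. For
$q=x_2t^2+x_1t+x_0$, write $F(q)=\sum_{j=0}^6F_jt^j$. Then
\begin{align*}
AF_6&=x_2^3+a_{44}x_2+a_{66},\\
AF_5&=(x_2^2+a_{44})x_1+a_{43}x_2+a_{65},\\
AF_3&=x_1^3+a_{43}x_0+a_{42}x_1+a_{41}x_2+a_{63}.
\end{align*}
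We have $F(q) \equiv \beta t+F_0$ for some $\beta$ if and only if
\begin{equation}\label{eq:triple}
F_5=0, \qquad F_3=\sqrt{F_6}.
\end{equation}
In that case $\beta^4=F_4+F_2^2+F_1^4$, and $\beta=0$ exactly when $q$ is
a tritangent.

Suppose $a_{43} \ne 0$. Over $L=\bbk(x_2)^\perf$ we can solve
\eqref{eq:triple} for $x_1$ and then for $x_0$. The resulting $q$ is not
defined over $\kbar$, so $\beta \ne 0$. The curve $x=q(t)$ is then
birational to $w^2+w=\beta t+F_0$, which is rational over $L$. Now apply
Lemma~\ref{lem:param}(3).

Suppose $a_{43}=0$. Then \eqref{eq:triple} does not involve $x_0$. Let $q$
be a tritangent and let $\bbk'$ be its field of definition. For every
constant $z$ we have $F(q+z) \equiv \beta(z)t+\varepsilon(z)$, where
$\beta(z)^4$ is a polynomial in $z$. This polynomial vanishes at $z=0$ and
has finitely many zeros, so it is not constant.

Choose a basis $e_1,\ldots,e_n$ of $\bbk'$ over $\bbk$. Put
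$L=\bbk(b_1,\ldots,b_n)^\perf$ and $z=\sum b_ie_i$. Let $\Omega$ be the
set of $\bbk$-embeddings of $\bbk'$ in $\kbar$, and let the $x_\omega$ be
the conjugates of $q+z$. The conjugates of $z$ are algebraically
independent over $\kbar$, hence so are the $\beta_\omega$. There are no
non-trivial relations, and Proposition~\ref{prop:sum} applies with
$t_0=\infty$.
\end{proof}

\subsection{The non-special case}

For the rest of the section, $a$ is an irreducible cubic with roots
$r_1,r_2,r_3$ and leading coefficient $\alpha$.

\begin{prop}\label{prop:nonspecial}
If $a$ is irreducible and $X$ is not special, then $X$ is unirational.
\end{prop}

The derivative of a tritangent is a constant. If $q'=0$, then
\eqref{eq:removable} shows that $q(r_i)$ is a root of the cubic polynomial
\[
(a_4'x+a_6')^2+a'^2(x^3+a_4x+a_6)
\]
at $t=r_i$. Since $q$ is determined by its three values $q(r_i)$, at most
$27$ of the $120$ tritangents have $q'=0$. We may therefore fix a Galois
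orbit $\mathcal{Q}$ of tritangents with non-zero derivative.

Let $q \in \mathcal{Q}$ and let $\bbk_q$ be its field of definition. Write
$q=\lambda t+\sigma^2$, where $\lambda \ne 0$ and $\deg\sigma \le 1$. Over
$\bbk_q$ we have $F(q) \equiv \delta$ for a constant $\delta$. We define
\begin{equation}\label{eq:data}
\begin{aligned}
c&=\lambda^{-3}, &\qquad G&=\lambda^{-2}(q^2+a_4+a\sigma),\\
f&=cAt+(ca'^2t+G)^2+G'^4, &\qquad \pi_q&=t^2+c^2A^2/f .
\end{aligned}
\end{equation}
Note that $f'=cA$, and that $f$ has degree $10$ with leading coefficient
$c^2\alpha^4$.

\begin{lem}\label{lem:monodromy}
The polynomials $f$ and $a$ are coprime. The map $\pi_q:\bbP^1\to\bbP^1$
is separable of degree $10$, with geometric monodromy group
$\frakS_{10}$. If $X$ is not special, then distinct elements of
$\mathcal{Q}$ give non-isomorphic covers over $\kbar$.
\end{lem}

\begin{proof}
Translating an exceptional curve over $q$ to $x=y=0$, we obtain the
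equation $y^2+ay=x^3+qx^2+b_4x$, with $b_4=q^2+a_4$. At a root of $a$ we
find
\[
\lambda^4\sqrt{f}=\lambda a'^2t+\lambda^2b_4+(b_4'+a'\sigma)^2
=\bigl(a'\sqrt{q}+b_4'+\lambda\sqrt{b_4}\bigr)^2 .
\]
This is non-zero by Lemma~\ref{lem:smooth}.

The coefficients of $t^{12}$ and $t^{11}$ in $t^2f+c^2A^2$ vanish, so
$\pi_q$ has degree $10$. Its derivative $c^3A^3/f^2$ vanishes to order $6$
at each $r_i$. Since $3\cdot 6=2\cdot 10-2$, the Riemann-Hurwitz formula
shows that there is no other ramification. Near $r_i$ we have
$\pi_q=r_i^2+(t-r_i)^2+O((t-r_i)^4)$. Thus each of the three branch points
has a single ramified preimage, of index $2$, and the inertia groups are
generated by transpositions. They generate the monodromy group, because
$\bbP^1$ is simply connected. A transitive group generated by
transpositions is the full symmetric group.

Suppose that $q$ and $\tilde q$ give isomorphic covers. An isomorphism
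fixes the three ramification points, so it is the identity. Hence
$f/c^2=\tilde f/\tilde c^2$. Differentiating gives $c=\tilde c$, and then
$f=\tilde f$ gives $G+\tilde G=(G'+\tilde G')^2$. Differentiating once
more, we get $G=\tilde G$.

Now $\tilde\lambda=\zeta\lambda$ with $\zeta^3=1$, and
$G=t^2+\lambda^{-2}(\sigma^4+a\sigma+a_4)$. Therefore
\[
s^4+as=(1+\zeta)a_4, \qquad \text{where } s=\sigma+\zeta\tilde\sigma .
\]
If $\zeta \ne 1$, we divide by $1+\zeta=(1+\zeta)^4$ and find that $X$ is
special. If $\zeta=1$, then $s=0$ because $a$ is not a cube. Hence
$q=\tilde q$.
\end{proof}

Let $L=\bbk(t_0)^\perf$, where $t_0$ is transcendental. The solutions of
$\pi_q(T)=t_0^2$ are the ten distinct roots of
\[
p(T)=(T^2+t_0^2)f(T)+c^2A(T)^2 .
\]
Since $p'(T)=(T^2+t_0^2)cA(T)$, we have
\begin{equation}\label{eq:logder}
p'(T)=0 \quad\text{and}\quad p(T) \ne 0 \qquad
\text{for } T=t_0,r_1,r_2,r_3 .
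\end{equation}
Let $\Omega$ be the set of pairs $\omega=(q,t_1)$ with $q\in\mathcal{Q}$
and $\pi_q(t_1)=t_0^2$. Let $S_q \subset \Omega$ be the set of ten pairs
with first entry $q$. For $\omega=(q,t_1)$ we put
\[
\xi=\frac{1}{t-t_0}+\frac{1}{t-t_1}, \qquad
x_\omega=q+\lambda^{-2}A\xi^2 .
\]

\begin{lem}\label{lem:traces}
The functions $x_\omega$ satisfy \eqref{eq:bisection} for
Galois-equivariant $g_\omega$, $\beta_\omega$, $\varepsilon_\omega$, with
\begin{equation}\label{eq:beta}
\beta_\omega^4=f(t_0)+\frac{c^2A(t_0)^2}{(t_0+t_1)^2}.
\end{equation}
Moreover, $\beta_{S_q}=0$ and $\varepsilon_{S_q} \in \wp(L\bbk_q)$.
\end{lem}

\begin{proof}
We work over the field of definition of $\omega$, which is perfect, and
make conjugate choices for conjugate pairs. Expanding, we get
\[
F(x_\omega)=F(q)+(cA\xi^3)^2+cAt\xi^4+(\lambda^{-2}a\sigma\xi^2)^2
+\lambda^{-2}(q^2+a_4)\xi^2 .
\]
Hence $F(x_\omega) \equiv \Phi_\omega$, where
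\[
\Phi_\omega=\delta+cA(\xi^3+t\xi^4)+G\xi^2 .
\]
Since $\xi=O(t^{-2})$ at infinity, the only poles of $\Phi_\omega$ are
$t_0$ and $t_1$.

Let $t_j$ be either of them, and put $\tau=t-t_j$ and
$\rho=1/(t_0+t_1)$. Then $\xi=\tau^{-1}(1+\rho\tau)^{-1}$, so
\[
\xi^2=\tau^{-2}+O(1), \qquad
\xi^3+t\xi^4=t_j\tau^{-4}+\rho\tau^{-2}+O(1).
\]
Also $A=A(t_j)+a'(t_j)^2\tau^2+O(\tau^4)$. The polar part of $\Phi_\omega$
is therefore
\[
cAt_j\,\tau^{-4}+(cA\rho+ca'^2t_j+G)\,\tau^{-2}+G'\tau^{-1},
\]
with coefficients evaluated at $t_j$. By \eqref{eq:reduce}, it reduces to
$\beta/\tau$ with $\beta^4=f(t_j)+c^2A(t_j)^2\rho^2$. For $j=1$ this is
$\rho^2p(t_1)=0$, and for $j=0$ it is \eqref{eq:beta}. Thus
\begin{equation}\label{eq:Phi}
\Phi_\omega=\wp(\gamma_\omega)+\frac{\beta_\omega}{t-t_0}
+\varepsilon_\omega,
\end{equation}
where $\gamma_\omega$ has poles only at $t_0,t_1$ and vanishes at
infinity. This proves the first assertion.

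Summing \eqref{eq:beta} over $S_q$ and using \eqref{eq:logder}, we get
\[
\beta_{S_q}^4=10f(t_0)+c^2A(t_0)^2
\left(\frac{p'(t_0)}{p(t_0)}\right)^2=0 .
\]
Similarly, at each root of $a$,
\[
\sum_{\omega \in S_q}\Phi_\omega(r_i)
=10\delta+G(r_i)\left(\frac{10}{r_i-t_0}+\frac{p'(r_i)}{p(r_i)}\right)^2
=0 .
\]
The function $\gamma=\sum_{\omega\in S_q}\gamma_\omega$ is defined over
$L\bbk_q$. By \eqref{eq:Phi}, we have $\varepsilon_{S_q}=\wp(\gamma(r_i))$
for $i=1,2,3$. Adding these three equalities gives
$\varepsilon_{S_q}=\wp\bigl(\sum_i\gamma(r_i)\bigr) \in \wp(L\bbk_q)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nonspecial}]
By Proposition~\ref{prop:sum} and Lemma~\ref{lem:traces}, it suffices to
show that every relation is a union of sets $S_q$.

Let $\Pi \subset \prod_q\frakS(S_q)$ be the image of $\Gal(\Lbar/L\kbar)$.
It preserves the space of relations. Since $L\kbar$ is purely inseparable
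over $\kbar(t_0^2)$, the group $\Pi$ acts on $S_q$ as the monodromy group
$\frakS_{10}$ of $\pi_q$.

Fix $q$. For $\tilde q \ne q$, let $N_{\tilde q}$ be the kernel of the
action of $\Pi$ on $S_{\tilde q}$. It acts non-trivially on $S_q$.
Otherwise the two actions would differ by an automorphism of
$\frakS_{10}$, which is inner, and the two covers would be isomorphic,
contrary to Lemma~\ref{lem:monodromy}. Being normal, $N_{\tilde q}$
induces on $S_q$ a group containing $\frakA_{10}$. As $\frakA_{10}$ is
perfect, the iterated commutator of all the $N_{\tilde q}$ does so too,
and it acts trivially outside $S_q$. Hence $\Pi$ contains every $3$-cycle
supported in $S_q$.

If $S$ is a relation and $g$ is such a $3$-cycle, then $S+gS$ is a
relation contained in $S_q$, with $0$ or $2$ elements. By \eqref{eq:beta},
the $\beta_\omega$ with $\omega \in S_q$ are distinct, so $S=gS$.
Therefore $S \cap S_q$ is empty or equal to $S_q$.
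\end{proof}

\subsection{The special case}

A special surface has the automorphism $x \mapsto \zeta x$ of order $3$
over $\kbar$, and the last assertion of Lemma~\ref{lem:monodromy} fails.
We remove this symmetry by passing to another elliptic fibration on a
purely inseparable cover of $X$.

\begin{prop}\label{prop:special}
Let $X$ be the del Pezzo surface $y^2+ay=x^3+a_6$, with $a$ irreducible.
There are a parameter field $L$ and a non-special del Pezzo surface
$X^\flat$ of degree $1$ over $L$, with $a_1=0$ and $a_3$ irreducible, such
that $L(X)^\perf \cong L(X^\flat)^\perf$ over $L$. In particular, $X$ is
unirational.
\end{prop}

\begin{proof}
The last assertion follows from the first, by
Proposition~\ref{prop:nonspecial} over $L$ and Lemma~\ref{lem:param}(2).

\smallskip
\emph{Step 1: the parameter field.}
Since $X$ is smooth, the constants
\[
B_i=\frac{a_6'(r_i)+a'(r_i)\sqrt{a_6(r_i)}}{a'(r_i)^4}
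\]
are non-zero. Consider the group $H$ of tuples
$(\lambda,\zeta_1,\zeta_2,\zeta_3)$ with
$\lambda=\zeta_i+B_i\zeta_i^4$ for $i=1,2,3$. It is defined over $\bbk$,
with the Galois group permuting the $\zeta_i$ as it permutes the $r_i$.
The map $\lambda:H \to \bbG_a$ is \'etale. The identity component $H^0$ is
thus smooth, connected and unipotent of dimension $1$, so
$H^0 \cong \bbG_a$. Let $L=\bbk(H^0)^\perf$ and $h_i=1/\zeta_i$, so that
\begin{equation}\label{eq:h}
\lambda h_i^4+h_i^3=B_i .
\end{equation}
Define a polynomial $m \in L[t]$ of degree at most $2$, and constants
$\kappa,\mu \in L$, by
\[
m(r_i)=a'(r_i)h_i+\sqrt{\lambda r_i}, \qquad
\kappa=\sum_i\frac{m(r_i)}{a'(r_i)}, \qquad \mu=1+\lambda\kappa .
\]
Put $q=\lambda t+m^2$. Then $q(r_i)=a'(r_i)^2h_i^2$ and $q'=\lambda$. By
\eqref{eq:removable} and \eqref{eq:h}, the poles of $F(q)$ at the $r_i$
are removable.

We will need expansions at the origin of $H^0$, where $\lambda$ is a local
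parameter and each $h_i$ has a simple pole. By \eqref{eq:h},
\begin{equation}\label{eq:orders}
\lambda h_i=1+O(\lambda^3), \qquad
\mu=C\lambda^{3/2}+O(\lambda^3), \qquad
C=\sum_i\frac{\sqrt{r_i}}{a'(r_i)} .
\end{equation}
Here $C^2=\alpha^{-2}\prod_{i<j}(r_i+r_j)^{-1} \ne 0$. In particular,
$\mu \ne 0$ and $\kappa=(1+\mu)/\lambda \ne 0$.

\smallskip
\emph{Step 2: the new fibration.}
Introduce a variable $u$ by the formulas
\[
x=\lambda t+z^2, \qquad z=m+\kappa a\xi, \qquad \xi=\frac{1}{t-u}.
\]
The field $K=L(X)(z)=L(t,u,w)$ is purely inseparable over $L(X)$. We
regard it as a function field over $L(u)$. By the choice of $\kappa$, we
have $z=O(t)$ at $t=\infty$, so $F(x)$ and $xz/a$ are regular there.

Choose $g_0 \in L(t)$, with poles only at the $r_i$, such that
$p=F(q)+\wp(qm/a+g_0)$ is a polynomial. Put $\Phi=F(x)+\wp(xz/a+g_0)$.
From $F(x)+\wp(xz/a)=(\lambda tx^2+a_6)/A+xz/a$ and
$x=q+\kappa^2A\xi^2$, we obtain
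\[
\Phi=p+\lambda\kappa^4tA\xi^4+\kappa^3A\xi^3+\kappa^2am\xi^2+\kappa q\xi .
\]
We substitute $t=u+1/\xi$. Since $\Phi$ is regular at $t=\infty$, the
result is a polynomial $\sum_{j=0}^4e_j\xi^j$ with $e_j \in L[u]$. Viewing
$a,A,m,q$ from now on as polynomials in $u$, we have
\begin{align*}
e_4&=\lambda\kappa^4uA, & e_2&=\lambda\kappa^4ua'^2+\kappa^2am,\\
e_3&=\mu\kappa^3A, & e_1&=\mu\kappa^3a'^2+\kappa^2(am)'+\kappa q .
\end{align*}

Thus $K=L(u,\xi,w_1)$ with $\wp(w_1)=\Phi$. Let $K^\flat$ be the subfield
generated over $L(u)$ by all squares of elements of $K$. It is generated
by $\xi^2$ and $w_2=w_1+e_3\xi^3+e_1\xi$, and
\begin{equation}\label{eq:flatAS}
\wp(w_2)=e_3^2\xi^6+e_4\xi^4+(e_2+e_1^2)\xi^2+e_0 .
\end{equation}
In the coordinates $x^\flat=A\xi^2$ and $y^\flat=aw_2$, this is the
elliptic curve
\begin{equation}\label{eq:flat}
(y^\flat)^2+ay^\flat
=\gamma(x^\flat)^3+b_2(x^\flat)^2+b_4x^\flat+Ae_0
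\end{equation}
over $L(u)$, where $\gamma=\mu^2\kappa^6$, $b_2=\lambda\kappa^4u$ and
$b_4=e_2+e_1^2$.

This curve has good reduction at $u=\infty$. To see this, write
$\Phi=\sum e_j^*\nu^j$ with $\nu=u+u^2\xi=ut/(t+u)$. For the valuation of
$L(t,u)$ at $u=\infty$, the function $\Phi$ is integral and $\nu$ reduces
to $t$. Hence all the $e_j^*$ are regular at $u=\infty$. Moreover,
$e_3^*=e_3/u^6$ is a unit there. The analogue of \eqref{eq:flatAS} with
$\nu$ in place of $\xi$ is an equation for the same field $K^\flat$, and
it has good reduction.

Multiplying \eqref{eq:flat} by $\gamma^2$ and rescaling gives a
Weierstrass equation over $L[u]$ with $a_1=0$, $a_3=\gamma a$ and
$J=\gamma b_4+b_2^2$. Its discriminant $\gamma^4a^4$ shows that it is
minimal over $L[u]$. By the good reduction at infinity, the minimal
discriminant over $\bbP^1$ has degree $12$. So a change of variables over
$L[u]$ brings the equation to the form \eqref{eq:W}, with the same $a_1$
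and $a_3$. Let $X^\flat$ be the resulting sextic. By construction,
$L(X^\flat)^\perf=K^\perf=L(X)^\perf$.

\smallskip
\emph{Step 3: $X^\flat$ is smooth and not special.}
Evaluate at $u=r_i$, and write $h=h_i$ and $B=B_i$. The formulas for $e_1$
and $e_2$ give
\[
a'\sqrt{b_2}+b_4'=a'^2\kappa^2(\lambda\kappa^2+h), \qquad
\sqrt{b_4}=a'^2M,
\]
where, using \eqref{eq:h},
\[
M=\mu\kappa^3+\kappa^2h+\kappa h^2=\lambda(\kappa+h)^4+(\kappa+h)^3+B .
\]
By \eqref{eq:orders}, $\kappa+h=(\mu+1+\lambda h)/\lambda$ has order $1/2$
in $\lambda$. Hence $M$ has order $0$, and $b_4(r_i) \ne 0$. Furthermore,
\[
a'\sqrt{b_2}+b_4'+b_2'\sqrt{b_4/\gamma}
=\frac{a'^2\kappa^2h(1+\lambda h)}{\mu}
=\frac{a'^2\kappa^2B}{\mu h^2} \ne 0 .
\]
By Lemma~\ref{lem:smooth}, $X^\flat$ is smooth. So it is a del Pezzo
surface of degree $1$.

Suppose that $J=s^4+\gamma as$ for a polynomial $s$. Then
$J'^4=(\gamma a')^4J$ at $r_i$. This says that
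$(a'\sqrt{b_2}+b_4')^2=a'^2\sqrt{\gamma b_4}$, or equivalently
\[
\kappa(\lambda\kappa^2+h)^2=\mu M .
\]
The right side has order $3/2$. On the other hand, $\kappa$ has order
$-1$, and $\lambda\kappa^2+h=(\mu^2+1+\lambda h)/\lambda$ has order at
least $2$. So the left side has order at least $3$, a contradiction.
\end{proof}

\section{Applications to unirationality}
\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:dP}]
Suppose first that the degree is $1$. If $a_1 \ne 0$, or if $a_1=0$ and
$a_3$ has a simple rational root, we use Proposition~\ref{prop:torsion}.
If $a_1=0$ and $a_3$ has a triple root, we use
Proposition~\ref{prop:triple}. If $a_1=0$ and $a_3$ is irreducible, we use
Proposition~\ref{prop:nonspecial} or~\ref{prop:special}.

A del Pezzo surface $X$ of degree $2$ has an equation $w^2+g_2w=g_4$ in
$\bbP(1,1,1,2)$, where $g_2 \ne 0$ and $g_4$ are ternary forms of degrees
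$2$ and $4$ (see \cite{DM}). Let $\phi:X \to \bbP^2$ be the projection.
The reduced curve $g_2=0$ either has a component isomorphic to
$\bbP^1_\bbk$, or is a pair of conjugate lines.

In the first case, let $L$ be the perfect closure of the function field of
that component. Let $P \in X(L)$ be the point over its generic point. The
differential of $\phi$ at $P$ has rank at most $1$, so the preimage $D$ of
some line over $L$ is singular at $P$. An anticanonical curve on $X_\Lbar$
is either integral or the sum of two distinct exceptional curves. Thus $D$
is reduced. As its singular point $P$ is not defined over $\kbar$, neither
is $D$. It follows that $D$ is a geometrically integral singular curve of
arithmetic genus $1$. Its normalization is a conic over the perfect field
$L$, hence is $\bbP^1_L$. Now apply Lemma~\ref{lem:param}(3).

In the second case, choose coordinates $(t_0:t_1:z)$ in which $g_2$ is an
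irreducible form in $t_0,t_1$. Write $g_4=\sum c_iz^{4-i}$, where $c_i$ is
a binary form of degree $i$. Adding $\sqrt{c_0}\,z^2$ to $w$, we may
assume $c_0=0$. Then $c_1 \ne 0$, since $X$ is smooth at $(0:0:1:0)$. With
$x=c_1z$ and $y=c_1w$, we see that $X$ is birational to
\[
y^2+c_1g_2\,y=x^3+c_2x^2+c_1c_3\,x+c_1^2c_4 .
\]
The root of $c_1$ is a simple rational root of $c_1g_2$, so
Proposition~\ref{prop:torsion}(2) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A smooth projective unirational surface has a rational point by the
Lang-Nishimura lemma. Conversely, suppose $X(\bbk) \ne \emptyset$. By
\cite{Isk}, there is a birational morphism from $X$ to a del Pezzo surface
or to a conic bundle over a smooth conic. So we may assume that $X$ is one
of these.

For a conic bundle, the base is $\bbP^1$ and the generic fiber becomes
rational over $\bbk(t)^\perf$. Hence $X$ is unirational by
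Lemma~\ref{lem:param}(1). A del Pezzo surface with a rational point is
rational if its degree is at least $5$ \cite[Theorem~29.4]{Manin}. It is
unirational in degree $4$ by \cite[Corollary~1.2]{DD}, in degree $3$ by
\cite{Kol02}, and in degrees $1$ and $2$ by Theorem~\ref{thm:dP}.

Finally, a smooth projective geometrically rational surface over a finite
field always has a rational point \cite[Corollary~27.1.1]{Manin}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fibrations}]
Embed $\bbk(B)$ in a parameter field $L$, taking $L=\bbk(t)^\perf$ in case
(2). Let $S$ be the base change of the generic fiber to $L$. In case (1),
$S$ is unirational by Theorem~\ref{thm:dP} and \cite[Corollary~1.2]{DD}.

In case (2), $S$ has a smooth projective model because $L$ is perfect. The
field $L$ is $C_1$, and every smooth projective geometrically rational
surface over a $C_1$ field has a rational point
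\cite[Theorem~IV.6.8]{Kol96}. So $S$ is unirational by
Theorem~\ref{thm:main}.

In both cases $\bbk(Y) \subset L(S)$ embeds in a parameter field, and we
conclude by Lemma~\ref{lem:param}(1).
\end{proof}

\end{document}
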